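\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{{\bf Steady water waves of arbitrary shape with vorticity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study periodic gravity waves on rotational flows of finite depth. For a generic vorticity function, and for every period and Bernoulli constant, we find the closure of the set of wave profiles: a smooth periodic curve is a limit of profiles if and only if it satisfies two elementary inequalities. When the vorticity may be chosen, any finite number of Fourier modes of the profile can be prescribed exactly. Neither smallness nor symmetry is assumed.
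\end{abstract}

\section{Introduction}

Since the work of Dubreil-Jacotin \cite{DJ} and of Constantin and Strauss \cite{CS}, periodic water waves with vorticity have mostly been obtained by bifurcation from parallel flows, and the typical result is a symmetric wave with one crest per period. How complicated can the surface be? Counter-currents allow several Fourier modes to bifurcate together. In this way Ehrnstr\"om, Escher and Wahl\'en \cite{EEW} found bimodal waves (see also \cite{AV}), and Ehrnstr\"om and Wahl\'en \cite{EW} found trimodal ones. Kozlov and Lokharu \cite{KL} reached an arbitrary number $N$ of modes. Their profiles have the form
\begin{equation}\label{KLform}
\eta(x)=d+t_1\cos k_1x+\dots+t_N\cos k_Nx+O(|t|^2),
\end{equation}
where the $k_j$ are close to the roots of a particular dispersion equation, the amplitudes are small and obey $|t|^2\le\epsilon|t_j|$, and the vorticity function changes with $t$. The same authors \cite{KL2} constructed small non-symmetric waves, which are not known to be periodic. Non-symmetric periodic gravity waves were recently obtained by Wang, Yan and Zhou \cite{WYZ}. These have an almost flat surface and carry three concentrated vortices, each with its own relation between the vorticity and the stream function. For non-symmetric waves with surface tension we refer to \cite{BBM,BES}, and for overhanging waves with constant vorticity to \cite{HW,CH}. All these results concern special families of shapes.

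Here we show that, up to an arbitrarily small error, every shape occurs. With gravity and mass flux equal to one, a wave with vorticity function $\omega$, Bernoulli constant $r$ and mean depth $d$ must satisfy
\begin{equation}\label{nec}
2\max y\le 3r,\qquad 2d\le 3r+2\int_0^1\omega(p)\,dp ,
\end{equation}
where the maximum is taken over the surface. We prove that for a generic $\omega\in C^\infty(\RR)$ there is no other restriction. For every period and every $r$, each smooth periodic curve subject to \eqref{nec} is a $C^\infty$-limit of wave profiles with this same $\omega$ and $r$. The curve may be large, non-symmetric and overhanging. If $\omega$ may depend on the curve, then it can be taken to be a polynomial, and finitely many Fourier coefficients of the profile can be prescribed exactly. This gives \eqref{KLform} for all commensurable wavenumbers, all amplitudes which keep the surface above the bottom, and arbitrary phases.

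The proof does not use bifurcation. We solve the Cauchy problem near the given curve and, by Runge's theorem, reproduce the solution approximately with two horizontal vortex sheets near the bottom. Such sheets are not in equilibrium. The main new step is to replace each sheet by a row of point vortices and to add very large circulations of alternating sign. These are almost invisible at a distance, but they make the row so stiff that it can carry the sheet. Finally, the vortices are smoothed, and vortices of different strength are placed at different levels of the stream function, so that one function $\omega$ serves for all of them. The combination of the Cauchy--Kovalevskaya and Runge theorems was used for steady Euler flows by Enciso and Peralta-Salas \cite{EP}. The smoothing of point vortices follows the stream function method of \cite{CPY,SV}. Concentrated vortices were put into water waves in \cite{SWZ}, and they are the source of asymmetry in \cite{WYZ}, the work closest to ours in method.

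The plan of the paper is the following. Sect.~2 contains the formulation, the proof of \eqref{nec} and the linear approximation near a given curve. In Sect.~3 we show that the free surface can be controlled by a harmonic function. The main results, Theorems \ref{Th1} and \ref{Th2}, are stated at the beginning of Sect.~4. The flow is built in Sect.~4.1--4.5, and the theorems are deduced in Sect.~4.6.

\section{Statement of the Problem}

We write $z=x+iy$ and place the bottom at $y=0$. A {\it profile} of period $\Lambda$ is a smooth embedded curve $\Sigma\subset\{y>0\}$ having a regular parametrization $Z:\RR\to\CC$ with $Z(\cdot+2\pi)=Z+\Lambda$. Profiles {\it converge} if they have parametrizations which converge uniformly with all derivatives. For graphs $y=\eta(x)$ this is the usual $C^\infty$ convergence. The mean depth is $d=\Lambda^{-1}\int y\,dx$, the integral being taken over one period of $\Sigma$.

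Let $D$ be the domain between the bottom and $\Sigma$, and let $\omega\in C^\infty(\RR)$. In the non-dimensional variables of \cite{KL}, a {\it wave} is a profile together with a $\Lambda$-periodic stream function $\psi\in C^\infty(\bar D)$ such that
\begin{equation}\label{P0}
\begin{aligned}
&\Delta\psi+\omega(\psi)=0\ \text{ in } D,\qquad \psi=0\ \text{ for } y=0,\\
&\psi=1,\quad |\nabla\psi|^2+2y=3r\ \text{ on }\Sigma .
\end{aligned}
\end{equation}
We divide all lengths by $\ell=\Lambda/2\pi$ and put $\beta=(\ell,r)$. The problem is then posed on the cylinder $\CC/2\pi\mathbb Z$ and reads
\begin{equation}\label{P}
\begin{aligned}
&\Delta\psi+\ell^2\omega(\psi)=0\ \text{ in } D,\qquad \psi=0\ \text{ for } y=0,\\
&\psi=1,\quad |\nabla\psi|^2=Q_\beta:=\ell^2(3r-2\ell y)\ \text{ on }\Sigma .
\end{aligned}
\end{equation}
All proofs are given in these variables.

\subsection{The flow force}

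Put $W=\psi_x-i\psi_y$ and $\Omega(p)=\int_0^p\omega$. For a closed curve $C$ let
\[
\cS(C)=\int_C W^2\,dz-2\ell^2\Omega(\psi)\,d\bar z .
\]
Curves going round the cylinder are oriented in the direction of increasing $x$, and small circles counterclockwise. This is a complex version of the classical flow force. If $\psi\in W^{2,4}$ and $-\Delta\psi=\ell^2\omega(\psi)+\varpi$, then
\begin{equation}\label{stokes}
d\big(W^2dz-2\ell^2\Omega(\psi)\,d\bar z\big)=-2i\,\varpi W\,dx\wedge dy ,
\end{equation}
because $\partial_{\bar z}W^2=W\Delta\psi$ and $2\partial_z\Omega(\psi)=\omega(\psi)W$. Along a curve on which $\psi$ is constant we have $W^2dz=-|W|^2d\bar z$. Hence the boundary conditions in \eqref{P} give
\begin{equation}\label{force}
\cS(\{y=0\})=-\int_0^{2\pi}\psi_y^2(x,0)\,dx,\qquad
\cS(\Sigma)=-F,
\end{equation}
where
\[
F=F(\Sigma,\beta,\omega):=\int_\Sigma\big(Q_\beta+2\ell^2\Omega(1)\big)\,dx .
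\]

\begin{proposition}\label{PropNec}
Every wave satisfies \eqref{nec}.
\end{proposition}

\begin{proof}
The first inequality says that $Q_\beta\ge0$ on $\Sigma$, which is clear. The second says that $F\ge0$. It holds because, by \eqref{stokes}, the two quantities in \eqref{force} are equal.
\end{proof}

\subsection{Linear approximation near a given curve}

We call a triple $(\Sigma_0,\beta_0,\omega_0)$, $\beta_0=(\ell_0,r_0)$, {\it admissible} if $\Sigma_0$ is a real-analytic profile of period $2\pi$, the function $\omega_0\in C_0^\infty(\RR)$ is analytic near $1$ with $\omega_0'(1)\ne0$, and
\[
Q_{\beta_0}>0\ \text{ on }\Sigma_0,\qquad F_0:=F(\Sigma_0,\beta_0,\omega_0)>0 .
\]
Fix such a triple. Let $D_0$ be the domain below $\Sigma_0$, let $\partial_n$ be the outer normal derivative, and put $\cN_t=\{\operatorname{dist}(z,\Sigma_0)<t\}$. The Cauchy--Kovalevskaya theorem gives an analytic solution of
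\[
\Delta\psi_*+\ell_0^2\omega_0(\psi_*)=0,\qquad \psi_*=1,\quad\partial_n\psi_*=\sqrt{Q_{\beta_0}}\ \text{ on }\Sigma_0
\]
in a tubular neighbourhood $\cN_{t_0}\subset\{y>0\}$. We take $t_0$ so small that $\omega_0'(\psi_*)$ does not vanish there. Choose a smooth vector field $\vartheta$ on $\Sigma_0$ with $\vartheta\cdot\nabla\psi_*=1$. When $\Sigma_0$ is the graph of a smooth function, we take $\vartheta$ vertical. Put
\[
\kappa=\frac{\vartheta\cdot\nabla(|\nabla\psi_*|^2-Q_{\beta_0})}{2\sqrt{Q_{\beta_0}}}\ \text{ on }\Sigma_0,\qquad
q_t=\begin{cases}\ell_0^2\omega_0'(\psi_*)&\text{in }\cN_t,\\0&\text{elsewhere.}\end{cases}
\]
The linear problem that we shall meet is
\begin{equation}\label{lin}
\Delta w+q_tw=0\ \text{ in }D_0,\qquad w|_{y=0}=0,\qquad \partial_nw=\kappa w\ \text{ on }\Sigma_0 .
\end{equation}
We use Carleman's unique continuation theorem: a solution of $\Delta w+qw=0$ with bounded $q$ in a plane domain is zero if it vanishes on an open subset.

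\begin{lemma}\label{LemLin}
For all but countably many $t\in(0,t_0)$ problem \eqref{lin} has only the trivial solution.
\end{lemma}

\begin{proof}
We argue as in \cite{FG}. Let $\mu_1(t)\le\mu_2(t)\le\dots$ be the eigenvalues, with respect to $L^2(D_0)$, of the form
\[
\int_{D_0}(|\nabla w|^2-q_tw^2)-\int_{\Sigma_0}\kappa w^2,\qquad w\in H^1(D_0),\quad w|_{y=0}=0 .
\]
The forms for two different values of $t$ are ordered, say $\mathfrak q'\le\mathfrak q$. Suppose that their $j$th eigenvalues coincide. Take a normalized $w$ in the span of the first $j$ eigenfunctions of $\mathfrak q$ which is orthogonal to the first $j-1$ eigenfunctions of $\mathfrak q'$. Then $\mu_j\le\mathfrak q'(w)\le\mathfrak q(w)\le\mu_j$. So $w$ is an eigenfunction of $\mathfrak q$, and it vanishes in the part of $D_0$ between the two collars. This contradicts unique continuation. Thus each $\mu_j(t)$ is strictly monotone and has at most one zero.
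\end{proof}

From now on we fix such a $t$. We write $\cN=\cN_t$, denote by $\chi$ the indicator function of $\cN$, and extend $\vartheta$ to a smooth field supported in $\cN_{t/4}$.

\section{Inverse problem for the free surface}

Let $\zeta\mapsto\tilde\zeta$ be a bounded linear extension operator from $W^{7/4,4}(\Sigma_0)$ to $W^{2,4}(D_0)$. For small $\zeta$ the map $\Theta=\mathrm{id}+\tilde\zeta\vartheta$ is a $C^{1,1/2}$-diffeomorphism of $\bar D_0$ onto the closure of the domain $D_\zeta$ below the curve $\Sigma_\zeta=\Theta(\Sigma_0)$. Given $V\in W^{2,4}(D_0)$ with $V|_{y=0}=0$, we write $u=V\circ\Theta^{-1}$.

Let $\mathcal P$ be the space of real harmonic functions $cy+\re\sum c_ke^{ikz}$, with finite sums over $k\in\mathbb Z$. Let $\mathcal H$ be the space of bounded harmonic functions on $\cN_{t/2}$, with the supremum norm. For $s\in\mathcal P$, $g\in\mathcal H$ and $h\in L^4(D_0)$ we consider the problem
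\begin{equation}\label{model}
\begin{aligned}
&\Delta u+\ell_0^2\chi\,[\omega_0(\psi_*+s+u)-\omega_0(\psi_*)]+h\circ\Theta^{-1}=0\ \text{ in }D_\zeta,\\
&\psi_*+s+g+u=1,\quad|\nabla(\psi_*+s+g+u)|^2=Q_\beta\ \text{ on }\Sigma_\zeta .
\end{aligned}
\end{equation}
The functions $g$ and $h$ will be the errors of our construction. The function $s$ serves to meet the constraints
\[
\Pi\zeta:=\Big(\int_{\Sigma_0}\zeta\varphi_i\Big)_{i=1}^{N'}=0,
\]
where $\varphi_1,\dots,\varphi_{N'}$ are given smooth, linearly independent functions on $\Sigma_0$. We allow $N'=0$.

\begin{theorem}\label{ThInv}
There is an $N'$-dimensional subspace $\cE\subset\mathcal P$ with the following property. For every small $\sigma>0$ there are $\delta_1\in(0,\sigma)$ and a continuous map $(g,h,\beta)\mapsto(\zeta,V,s)$, defined for $\|g\|,\|h\|,|\beta-\beta_0|\le\delta_1$, such that $s\in\cE$, \eqref{model} holds, $\Pi\zeta=0$ and $\|\zeta\|,\|V\|,\|s\|\le\sigma$.
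\end{theorem}

\begin{proof}
We compose the equations \eqref{model} with $\Theta$ and add $\Pi\zeta=0$. For $s$ in a finite-dimensional space this gives an equation defined by a $C^1$ map with values in
\[
L^4(D_0)\times W^{7/4,4}(\Sigma_0)\times W^{3/4,4}(\Sigma_0)\times\RR^{N'} .
\]
Indeed, $W^{1,4}(D_0)$ is a Banach algebra, $\chi\circ\Theta=\chi$, and all derivatives of $g$ in $\cN_{t/3}$ are controlled by $\|g\|$. The map vanishes when $\beta=\beta_0$ and the other arguments are zero. Its derivative at this point with respect to $(\zeta,V,s)$ is
\[
\big(\Delta w+q_tw,\ \ w+\zeta,\ \ 2\sqrt{Q_{\beta_0}}\,(\partial_nw+\kappa\zeta),\ \ \Pi\zeta\big),\qquad w=V+s .
\]
The operator of problem \eqref{lin} is Fredholm of index zero. By Lemma \ref{LemLin}, the first three components therefore define an isomorphism in $(\zeta,V)$. For given $s$ they vanish exactly when $w=w_s$ and $\zeta=-w_s|_{\Sigma_0}$, where $w_s$ solves \eqref{lin} with the bottom condition replaced by $w_s=s$.

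We claim that $s\mapsto\Pi w_s$ maps $\mathcal P$ onto $\RR^{N'}$. Otherwise a non-zero combination $\varphi$ of the $\varphi_i$ is orthogonal on $\Sigma_0$ to every $w_s$. Let $w^*$ solve \eqref{lin} with the surface condition replaced by $\partial_nw^*-\kappa w^*=\varphi$. Green's formula gives
\[
\int_0^{2\pi}s(x,0)\,w^*_y(x,0)\,dx=\int_{\Sigma_0}w_s\varphi=0 .
\]
Since $s(\cdot,0)$ is an arbitrary trigonometric polynomial, $w^*$ has zero Cauchy data on the bottom. Hence $w^*=0$ and $\varphi=0$, a contradiction.

Now choose $\cE$ so that it is mapped isomorphically onto $\RR^{N'}$. Then the whole derivative is invertible, and the implicit function theorem applies.
\end{proof}

The surface is smoother than the theorem indicates, with bounds that do not involve the vorticity. We show this by tangential differentiation in hodograph variables, as in \cite{CE,CS2}.

\begin{lemma}\label{LemReg}
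For $m\ge1$ and $\epsilon>0$ the following holds when $\sigma$ is small enough. Let $\|\zeta\|,\|V\|,\|s\|,\|g\|,|\beta-\beta_0|\le\sigma$. Suppose that $\psi=\psi_*+s+g+u$ satisfies the equation in \eqref{P} in $D_\zeta\cap\cN_{t/2}$, for some smooth $\omega$, and the two conditions on $\Sigma_\zeta$. Then $\zeta$ is smooth and $\|\zeta\|_{C^m}<\epsilon$.
\end{lemma}

\begin{proof}
Near a point of $\Sigma_0$ take Cartesian coordinates $(X,Y)$ with the $Y$-axis along the outer normal. In $D_\zeta\cap\cN_{t/3}$ the function $\psi$ is bounded in $C^{1,1/2}$ and is $C^1$-close to $\psi_*$. So we can regard $Y$ as a function of $X$ and $p=\psi$ on a rectangle of fixed size with top side $p=1$. It is bounded in $C^{1,1/2}$, and $Y_p$ is bounded away from zero. With $\mathfrak L(\nabla Y)=(1+Y_X^2)/(2Y_p)$ the equations become
\[
\partial_X\mathfrak L_{Y_X}+\partial_p\big(\mathfrak L_{Y_p}-\ell^2\Omega(p)\big)=0,\qquad \mathfrak L_{Y_p}=-Q_\beta/2\ \text{ for }p=1 .
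\]
The Hessian of $\mathfrak L$ is positive definite, and $Q_\beta$ is affine in $(X,Y)$. The term $\Omega(p)$ disappears when we take difference quotients in $X$. A difference quotient $w$ of $Y$ thus solves a conormal problem
\[
\operatorname{div}(\mathbf A\nabla w+\mathbf g)=0,\qquad(\mathbf A\nabla w+\mathbf g)\cdot(0,1)=c'+c''w\ \text{ for }p=1,
\]
with bounded constants $c',c''$, with $\mathbf g=0$, and with $\mathbf A$ uniformly positive and bounded in $C^{1/2}$. The Schauder estimate for such problems (\cite[Sect.~9]{ADN}; see also \cite{CS2}) bounds $w$ in $C^{1,1/2}$, on a smaller rectangle adjacent to the top side, in terms of $\sup|w|$ and the $C^{1/2}$-norms of the data. Hence $Y_X$ is bounded in $C^{1,1/2}$.

If $Y,\dots,\partial_X^jY$ are bounded in $C^{1,1/2}$, then the difference quotients of $\partial_X^jY$ solve a problem of the same type with $\mathbf g$ bounded in $C^{1/2}$. By induction, all derivatives of $Y(\cdot,1)$ are bounded independently of $\omega$ and $\sigma$. The same is then true of $\zeta$. Since $\sup|\zeta|\le C\sigma$, interpolation finishes the proof.
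\end{proof}

\section{Existence of waves of arbitrary shape}

We give $C^\infty(\RR)$ the topology of locally uniform convergence of all derivatives.

\begin{theorem}\label{Th1}
There is a dense $G_\delta$ set $\mathcal G\subset C^\infty(\RR)$, containing entire functions, with the following property. Let $\omega\in\mathcal G$, $\Lambda>0$ and $r\in\RR$. A profile $\Sigma$ of period $\Lambda$ is a limit of free surfaces of $\Lambda$-periodic solutions of \eqref{P0}, with these $\omega$ and $r$, if and only if it satisfies \eqref{nec}. If $\Sigma$ is moreover symmetric about $x=0$, the solutions can be taken even in $x$.
\end{theorem}

\begin{theorem}\label{Th2}
Let $f$ be a smooth positive $\Lambda$-periodic function. Suppose that its graph satisfies \eqref{nec}, with strict inequalities, for some $r$ and some $\omega=\omega_*\in C^\infty(\RR)$. Let $N,m\ge1$, $\epsilon>0$, and let $I$ be a bounded interval. Then there are a polynomial $\omega$ with $|\omega-\omega_*|<\epsilon$ on $I$ and a $\Lambda$-periodic solution of \eqref{P0}, with the given $r$, whose surface $y=\eta(x)$ satisfies
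\[
\|\eta-f\|_{C^m}<\epsilon,\qquad\int_0^\Lambda(\eta-f)\,e^{2\pi ikx/\Lambda}\,dx=0\quad\text{for }|k|\le N .
\]
If $f$ is even, the solution can be taken even.
\end{theorem}

For the $\omega\in\mathcal G$ with $\int_0^1\omega>0$, which exist by density, the second inequality in \eqref{nec} follows from the first. For such a vorticity function, every positive periodic $f$ with $f\le3r/2$ is a limit of wave profiles. To compare with \cite{KL}, take $\omega_*(p)=bp$ with $b>0$ and
\[
f(x)=d+t_1\cos(k_1x+\theta_1)+\dots+t_N\cos(k_Nx+\theta_N)>0 ,
\]
with arbitrary commensurable $k_j$. Theorem \ref{Th2} then yields, for every $r>\frac23\max f$, a wave with exactly these modes and an arbitrarily small remainder.

Unlike the waves of \cite{KL}, ours are not close to a parallel flow, since they contain many strong eddies, and no uniqueness is claimed. We also do not decide whether every analytic profile is attained exactly for a suitable $\omega$.

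\subsection{A family of vorticity functions}

Let $\sqrt\lambda$ be the first positive zero of the Bessel function $J_0$. The function
\[
U(X)=\frac{J_0(\sqrt\lambda|X|)}{\sqrt\lambda J_1(\sqrt\lambda)}\ \text{ for }|X|\le1,\qquad U(X)=-\log|X|\ \text{ for }|X|\ge1
\]
solves $-\Delta U=\lambda U_+$ in $\RR^2$. Let $\cE_\sigma=\{s\in\cE:\|s\|\le\sigma\}$. By a {\it list} we mean a finite system of continuous functions $\varkappa_1(s)>\dots>\varkappa_M(s)\ge1$ on $\cE_\sigma$. Given a list, put $A=2+U(0)\max\varkappa_1$. Let $f_0$ be the continuous function which equals $\lambda p_+$ for $p\le A$, vanishes for $p\ge A+1$, and is affine in between. For $L>0$ we define an odd continuous function $\omega^L_s$ by
\begin{equation}\label{omegaL}
\omega_s^L(p)=\sum_{i=1}^Me^{2L_i/\varkappa_i(s)}f_0(p-L_i),\quad p\ge0,\qquad L_i=L+(A+1)i .
\end{equation}
It vanishes on $[-L,L]$. Both theorems will follow from the next statement.

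\begin{proposition}\label{PropMain}
Let an admissible triple, constraints $\Pi$, $m\ge1$ and $\epsilon>0$ be given. Then there are $\sigma>0$, a neighbourhood $\mathfrak B$ of $\beta_0$ and a list with the following property. For any list containing this one, and for all large $L$, there exist $\delta,T>0$ such that, if $\beta\in\mathfrak B$ and $\omega_s$ are smooth functions depending continuously on $s\in\cE_\sigma$ in $C[-T,T]$ with
\begin{equation}\label{close}
|\omega_s-\omega_0-\omega_s^L|\le\delta\ \text{ on }[-T,T],
\end{equation}
then for some $s\in\cE_\sigma$ problem \eqref{P} with $\omega=\omega_s$ has a smooth solution with surface $\Sigma_\zeta$, where $\Pi\zeta=0$ and $\|\zeta\|_{C^m}<\epsilon$.
\end{proposition}

The proof occupies Sect.~4.2--4.5. Its parameters are chosen in the order
\[
\sigma,\ \ \delta_1,\ \ \delta_2,\ \ P,\ \ B_2,\ \ K,\ \ n,\ \ R,\ \ \delta_3,\ \ L,\ \ T,\ \ \delta ,
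\]
and each may depend on the preceding ones. The larger list enters only after $n$ has been fixed. All estimates are uniform in the unknowns and in $\beta\in\mathfrak B$.

\subsection{Two vortex sheets}

We take $\sigma$ so small that Theorem \ref{ThInv} and Lemma \ref{LemReg} apply, and that
\begin{equation}\label{sigma}
\int_0^{2\pi}V_y^2(x,0)\,dx\le\frac{F_0}8,\qquad|F(\Sigma_\zeta,\beta,\omega)-F_0|\le\frac{F_0}4
\end{equation}
whenever $\|\zeta\|,\|V\|,|\beta-\beta_0|\le\sigma$ and $|\omega-\omega_0|\le\sigma$ on $[0,1]$. Theorem \ref{ThInv} gives $\delta_1$. Fix $H>0$ with $\cN\subset\{y>5H\}$, and note that $u=V$ for $y\le5H$.

The Green function of the half-cylinder $y>0$, normalized by $-\Delta G=2\pi\delta_{z'}$, is
\[
G(z,z')=\log\Big|\sin\frac{z-\bar z'}2\Big|-\log\Big|\sin\frac{z-z'}2\Big| .
\]
We write $\mathbf G\nu$ for the potential of a measure $\nu$ and put
\[
v_*=\frac1{2\pi}\mathbf G\big[\ell_0^2\chi\omega_0(\psi_*)\big],\qquad P_*=\psi_*-v_* .
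\]
Then $P_*$ is harmonic in $\cN$. Choose $C_0$ so that $|s|+|v_*|+|u|+|p|<C_0$ in $D_\zeta$ for all $p\in\operatorname{supp}\omega_0$ and $\|\zeta\|,\|V\|,\|s\|\le\sigma$.

Let $\delta_2<\min(\delta_1/3,H/2,1/2)$ be a small number, to be specified in \eqref{hest}, and put $\mathfrak B=\{|\beta-\beta_0|\le\delta_2\}$. Take $t'\in(t/2,t)$ and a closed topological disc $\mathcal Z\subset D_0\setminus\bar\cN$ such that $\cN\setminus\cN_{t'}$ and $D_0\setminus(\cN\cup\mathcal Z)$ have area at most $\delta_2$. Such a disc is obtained from the annulus $D_0\setminus\bar\cN$ by removing thin margins and a thin cut. There exists $P\in\mathcal P$ with
\begin{equation}\label{runge}
|P-P_*|\le\delta_2\ \text{ in }\cN_{t'},\qquad P\ge C_0+1\ \text{ on }\mathcal Z .
\end{equation}
Indeed, for a suitable $c$ the function $P_*-cy$ is the real part of a holomorphic function in $\cN$, and so is $C_0+2-cy$ near $\mathcal Z$. The map $z\mapsto e^{iz}$ takes $\bar\cN_{t'}\cup\mathcal Z$ to a compact set whose complement has two components, containing $0$ and $\infty$. Runge's theorem now provides an approximation by Laurent polynomials in $e^{iz}$.

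For $s\in\cE_\sigma$ let $\Psi_s$ be the continuous function which equals $-v_*$ for $0\le y\le H$, equals $P+s$ for $y\ge3H$, and is harmonic in between. The measure $\nu_s=-\Delta\Psi_s/2\pi$ is carried by the lines $y=H$ and $y=3H$, on which it has smooth densities $\rho^0_1(x)$ and $\rho^0_2(x)$, affine in $s$. The function $\Psi_s^0=\Psi_s-\mathbf G\nu_s$ is harmonic for $y>0$ and vanishes on the bottom.

To balance the total forces on the two sheets, we add oscillating terms to the densities and allow small shifts. Define $B_1>0$ by $8\pi^3B_1^2=F_0$. For $B_2>0$ and a large integer $K$ put
\begin{align*}
\rho_1(x)&=\rho_1^0(x)+B_1\big(e^{KH}\cos Kx+e^{2KH}\cos2Kx\big),& a_1&=iH+\frac{i\tau}K,\\
\rho_2(x)&=\rho_2^0(x)+B_2\big(e^{KH}\cos Kx-e^{2KH}\cos2Kx\big),& a_2&=3iH+\frac{i\tau+\alpha}K,
\end{align*}
where $\tau\in[-1,1]$, $\alpha\in\CC$ and $|\alpha|\le1/4$. Let
\[
\Phi^{\rm sh}(z)=\Psi_s^0(z)+\sum_{l=1}^2\int_0^{2\pi}G(z,a_l+x')\rho_l(x')\,dx' .
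\]

\begin{lemma}\label{LemSheet}
One can choose $B_2$ and then $K>4/\delta_2$ so that the following holds.

{\rm(i)} $|\Phi^{\rm sh}-P-s|<\delta_2$ in $(D_0\cup\cN)\cap\{y\ge4H\}$, and the set where $0<y<4H$ and $|\Phi^{\rm sh}-s|<C_0+1$ has area less than $\delta_2$.

{\rm(ii)} Let $\psi=\Phi^{\rm sh}+v_*+V$ for $y\le5H$, where $\|V\|\le\sigma$, and let $|F-F_0|\le F_0/4$. Then $\int_0^{2\pi}\psi_y^2(x,0)\,dx-F$ is greater than $F_0/2$ for $\tau=-1$ and less than $-F_0/2$ for $\tau=1$.

{\rm(iii)} If in addition the term $\Omega(\psi)$ in $\cS$ is bounded by $\|\omega_0\|_{L^1}+1$, then
\[
\Big|\alpha+\frac{\cS(\{y=2H\})+F}{4\pi^3iB_1B_2}\Big|<\frac15 .
\]
\end{lemma}

\begin{proof}
As $K\to\infty$ we have $\Phi^{\rm sh}=\Psi_s+\Psi^{\rm osc}+o(1)$, uniformly on bounded sets and in $C^1$ near the lines $y=0$ and $y=2H$. Here $\Psi^{\rm osc}$ is the potential of the oscillating terms. It is found from
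\begin{equation}\label{osc}
\int_0^{2\pi}\!G(z,a+x')\cos kx'\,dx'=\frac\pi k\big(e^{-k|y-\im a|}-e^{-k(y+\im a)}\big)\cos k(x-\re a).
\end{equation}

(i) For $y\ge4H$ formula \eqref{osc} gives $\Psi^{\rm osc}=O(1/K)$. For fixed $y\in(0,4H)$ with $y\ne2H$, the function $\Psi^{\rm osc}$ is a trigonometric polynomial of degree two in $Kx$ whose leading coefficient tends to infinity. The measure of the set of $x$ where it stays below a fixed bound therefore tends to zero. It remains to integrate in $y$.

(ii) Near the bottom $\Psi_s+v_*=0$, and so
\[
\psi_y(x,0)=V_y(x,0)+2\pi B_1\big(e^{-\tau}\cos Kx+e^{-2\tau}\cos2Kx\big)+o(1).
\]
The Riemann--Lebesgue lemma holds uniformly on precompact sets of continuous functions. Hence
\[
\int_0^{2\pi}\psi_y^2\,dx=\frac{F_0}2\big(e^{-2\tau}+e^{-4\tau}\big)+\int_0^{2\pi}V_y^2\,dx+o(1),
\]
and the claim follows from \eqref{sigma}.

(iii) On the line $y=2H$ the contribution of $\Psi^{\rm osc}$ to $W$ is
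\[
i\pi\sum_{k=K,\,2K}e^{kH}\big(B_1e^{ik(z-a_1)}\mp B_2e^{-ik(z-a_2)}\big)+o(1),
\]
with the upper sign for $k=K$. The integral of its square is $4\pi^3B_1B_2(e^{i\alpha}-e^{2i\alpha})+o(1)$. Up to $o(1)$, the rest of $W$ lies in a precompact set independent of $B_2$ and $K$, so the cross terms are $o(1)$. Thus
\[
\cS(\{y=2H\})+F=4\pi^3B_1B_2(e^{i\alpha}-e^{2i\alpha})+O(1)+o(1),
\]
where $O(1)$ is independent of $B_2$. Since $|e^{i\alpha}-e^{2i\alpha}+i\alpha|\le2|\alpha|^2\le1/8$, it suffices to take first $B_2$ and then $K$ large.
\end{proof}

We denote by $\mathcal U$ the closure of $D_0\cup\cN$ with the strips $|y-H|<\delta_2$ and $|y-3H|<\delta_2$ removed. Its distance from the sheets is at least $\delta_2/2$.

\subsection{Rows of point vortices}

Let $n$ be a large even integer and $x_j=2\pi j/n$, $j\in\mathbb Z/n\mathbb Z$. For $\xi\in\CC^n$ put $\hat\xi_k=n^{-1}\sum_j\xi_je^{-ikx_j}$, $-n/2<k\le n/2$, and define
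\[
\Xi=\big\{\xi:\ \hat\xi_{n/2}=0,\quad|\hat\xi_k|\le n^{-3/2}\text{ for }|k|\le n/4,\quad|\hat\xi_k|\le n^4\text{ for all }k\big\}.
\]
We replace the $l$th sheet by $n$ vortices with strengths and positions
\begin{equation}\label{row}
\begin{aligned}
&\gamma_j=(-1)^j\Gamma+\theta_j,\qquad z_j=a_l+x_j+(-1)^j\xi_j/\Gamma,\qquad\xi\in\Xi,\\
&\Gamma=l\,e^{\sqrt n},\qquad\theta_j=\frac{2\pi}n\rho_l(x_j)+(-1)^jn^2\cos\Big(x_j+\frac\pi{2n}\Big).
\end{aligned}
\end{equation}
Each row has its own $\xi$; we omit the index $l$ where possible. The strengths depend only on $s$. The last term of $\theta_j$ serves to separate them: the values of the cosine at different nodes differ by at least $4/n^2$. So for large $n$ the $2n$ functions $|\gamma_j(s)|$, suitably ordered, form a list. This is the list of Proposition \ref{PropMain}.

Let $\Phi^{\rm pt}=\Psi_s^0+\sum\gamma_jG(\cdot,z_j)$, with the sum over both rows, and let $W^{\rm pt}=2\partial_z\Phi^{\rm pt}$. Define $E_j^{\rm pt}$ by
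\[
W^{\rm pt}(z)=-\frac{\gamma_j}{z-z_j}+E_j^{\rm pt}+O(|z-z_j|).
\]
Let $C_j$ be the circle $|z-a_l-x_j|=1/n$; it surrounds $z_j$ and no other vortex. Finally, put $A_k=\frac12(n/2-|k|)^2$.

\begin{lemma}\label{LemRow}
As $n\to\infty$, we have $\Phi^{\rm pt}\to\Phi^{\rm sh}$ in $C^1(\mathcal U)$ and $W^{\rm pt}=O(\Gamma n\log n)$ on $C_j$. Moreover, in each row
\begin{equation}\label{Eest}
\widehat{E^{\rm pt}}_k+A_k\hat\xi_k=\begin{cases}O(\log n),&|k|\le n/4,\\O(n^3\log n),&\text{all }k.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be harmonic and bounded by $1$ in a strip of fixed width around the $l$th sheet. Since $|\xi_j|\le n^5$, Taylor's formula gives
\[
\sum_j\gamma_j\phi(z_j)=\sum_j\big[\gamma_j\phi+\xi_j\phi_z+\bar\xi_j\phi_{\bar z}\big](a_l+x_j)+O(n^Ce^{-\sqrt n}).
\]
By analyticity, the discrete Fourier coefficients of $\phi$, $\phi_z$ and $\phi_{\bar z}$ at the nodes are $O(e^{-c|k|})$. The two alternating parts of $\gamma_j$ have frequencies $n/2$ and $\pm(n/2-1)$, so they contribute $O(n^3e^{\sqrt n-cn/2})$. The terms containing $\xi$ are bounded by $Cn\sum_k|\hat\xi_k|e^{-c|k|}=O(n^{-1/2})$. What remains is a Riemann sum. Therefore, uniformly in $\phi$,
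\begin{equation}\label{quad}
\sum_j\gamma_j\phi(z_j)\to\int_0^{2\pi}\rho_l(x')\phi(a_l+x')\,dx' .
\end{equation}
Applied to $G(z,\cdot)$ and its $z$-derivatives, this proves the first assertion.

We have $2\partial_zG=\cK(z-\bar z')-\cK(z-z')$, where $\cK(z)=\frac12\cot\frac z2=z^{-1}+O(z)$. By \eqref{quad}, the other row and all the image terms contribute $O(1)$ to $W^{\rm pt}$ near a given row. The bound on $C_j$ follows, and also
\[
E_j^{\rm pt}=-\sum_{j'\ne j}\gamma_{j'}\cK(z_j-z_{j'})+O(1),
\]
where the sum is over the same row. We expand in the displacements. The term of order $\Gamma$ vanishes, because $\cK$ is odd and $n$ is even. This leaves
\begin{equation}\label{Eexp}
E_j^{\rm pt}=-\sum_{j'\ne j}\frac{\xi_{j'}-(-1)^{j'-j}\xi_j}{4\sin^2\frac12(x_j-x_{j'})}-\sum_{j'\ne j}\theta_{j'}\cK(x_j-x_{j'})+O(1).
\end{equation}
The classical identity
\[
\sum_{j=1}^{n-1}\frac{1-\cos kx_j}{4\sin^2(x_j/2)}=\frac{|k|(n-|k|)}2,\qquad|k|\le n,
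\]
used for $k$ and for $n/2$, shows that the first sum in \eqref{Eexp} is the Fourier multiplier $A_k$ applied to $\xi$. The second sum is a convolution whose kernel has $\ell^1$-norm $O(n\log n)$. Since $\hat\theta_k=O(1/n)$ for $|k|\le n/4$ and $\hat\theta_k=O(n^2)$ for all $k$, we obtain \eqref{Eest}.
\end{proof}

\subsection{Vortex cores}

Fix $n$ and a list containing all the $|\gamma_j|$. In this subsection $j$ runs over both rows. If $|\gamma_j|=\varkappa_i$, we put
\[
\hat L_j=L_i,\qquad\varrho_j=\ell^{-1}e^{-\hat L_j/|\gamma_j|}.
\]
The ordering of the list implies that, as $L\to\infty$,
\begin{equation}\label{scale}
\ell^2\varrho_j^2\,\omega_s^L(\hat L_j+p)\to\lambda p_+\quad\text{uniformly for }-\hat L_j\le p\le A .
\end{equation}
Indeed, the $i$th term of \eqref{omegaL} gives exactly $\lambda p_+$, and the later terms vanish. A term with $i'<i$ has the factor $\exp(2L_{i'}/\varkappa_{i'}-2L_i/\varkappa_i)$, which tends to zero since $\varkappa_{i'}>\varkappa_i$.

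Let $\DD_R=\{|X|<R\}$, where $\log R=(A+1)M+2C_0+3$. For a function $\mu$ on $\DD_R$ write
\[
\langle\mu\rangle=\frac1{2\pi}\int\mu\,dX,\qquad\mathbf N\mu(X)=-\frac1{2\pi}\int\log|X-X'|\,\mu(X')\,dX' .
\]
Then $\mathbf N(\lambda U_+)=U$ and $\langle\lambda U_+\rangle=1$. On $\mathcal X=C(\bar\DD_R)\times\RR\times\RR^2$ we define
\[
\mathcal L(w,c,b)=\Big(w-\mathbf N\dot\mu-c,\ \ \langle\dot\mu\rangle,\ \ \int_{\DD_1}wX\,dX\Big),\qquad\dot\mu=(\lambda w+b\cdot X)\mathbf 1_{\DD_1}.
\]

\begin{lemma}\label{LemCore}
The operator $\mathcal L$ is an isomorphism of $\mathcal X$.
\end{lemma}

\begin{proof}
It is a compact perturbation of the identity, so we only check injectivity. Let $\mathcal L(w,c,b)=0$ and extend $w$ to the plane as $\mathbf N\dot\mu+c$. Since $\langle\dot\mu\rangle=0$, we have $w\to c$ and $\nabla w=O(|X|^{-2})$ at infinity. Multiply the equation $-\Delta w=\dot\mu$ by $\nabla U$, which satisfies $-\Delta\nabla U=\lambda\mathbf 1_{\DD_1}\nabla U$, and integrate by parts. This gives $\int_{\DD_1}(b\cdot X)\nabla U=0$, that is, $b=0$.

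The $k$th angular mode of $w$, $k\ge0$, is now a multiple of $J_k(\sqrt\lambda|X|)$ in $\DD_1$ and of $|X|^{-k}$ outside. If it is not zero, then $C^1$ matching requires
\[
0=\sqrt\lambda J_k'(\sqrt\lambda)+kJ_k(\sqrt\lambda)=\sqrt\lambda J_{k-1}(\sqrt\lambda).
\]
The functions $J_1=-J_{-1},J_2,J_3,\dots$ are positive on $(0,\sqrt\lambda]$, so $k=1$. This mode is excluded by $\int_{\DD_1}wX=0$. Hence $w=0$ and $c=0$.
\end{proof}

To each vortex we attach an unknown $Y_j=(w_j,c_j,b_j)\in\mathcal X$ with $\|Y_j\|\le\delta_3\le1$, and we put
\[
U_j=|\gamma_j|U+w_j,\qquad\mu_j=\ell^2\varrho_j^2\,\omega_s^L(\hat L_j+U_j)+(b_j\cdot X)\mathbf 1_{\DD_1}\quad\text{on }\DD_R .
\]
The discs $|z-z_j|\le R\varrho_j$ are called the cores. Let $\nu$ vanish outside the cores and be given in them by
\[
2\pi\nu(z_j+\varrho_jX)=\sgn\gamma_j\ \varrho_j^{-2}\mu_j(X).
\]
We define $\Phi=\Psi_s^0+\mathbf G\nu$. By \eqref{scale}, $\langle\mu_j\rangle=|\gamma_j|+O(\delta_3)+o(1)$ as $L\to\infty$, and the cores shrink to points. Consequently,
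\begin{equation}\label{corept}
\Phi-\Phi^{\rm pt}=O(\delta_3)+o(1)\quad\text{in }C^1\text{ on }\mathcal U\text{ and on the circles }C_j .
\end{equation}

Let $\psi=\Phi+v_*+V$ for $y\le5H$, where $\|V\|\le\sigma$. Since $\hat L_j=|\gamma_j|\log(1/\ell\varrho_j)$, we can write
\begin{equation}\label{inner}
\sgn\gamma_j\ \psi(z_j+\varrho_jX)-\hat L_j=\mathbf N\mu_j(X)+\big(\langle\mu_j\rangle-|\gamma_j|\big)\log\frac1{\varrho_j}+e_j(X).
\end{equation}
The remainder $e_j$ consists of $|\gamma_j|\log\ell$ and of terms which are bounded in $C^1$ as functions of $z$ near $z_j$. Thus $e_j=O(1)$ and $\nabla_Xe_j=O(\varrho_j)$ as $L\to\infty$. We want the left-hand side of \eqref{inner} to equal $U_j$. This is so if the vector
\[
\mathfrak D_j=\Big(U_j-\mathbf N\mu_j-c_j-e_j+e_j(0),\ \ \langle\mu_j\rangle-|\gamma_j|-\frac{c_j-e_j(0)}{\log(1/\varrho_j)},\ \ \int_{\DD_1}w_jX\,dX\Big)
\]
vanishes. The function $(U_j)_+-|\gamma_j|U_+-w_j\mathbf 1_{\DD_1}$ is bounded by $\delta_3$ and is supported in the thin annulus $|U|\le\delta_3$. Its $L^2$-norm is therefore $o(\delta_3)$. Together with \eqref{scale} this gives
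\[
\|\mathfrak D_j-\mathcal LY_j\|\le o(\delta_3)+o(1),
\]
where the first term is independent of $L$ and the second tends to zero as $L\to\infty$. Hence, if $\delta_3$ is small and then $L$ is large,
\begin{equation}\label{Ynew}
Y_j':=Y_j-\mathcal L^{-1}\mathfrak D_j\quad\text{satisfies}\quad\|Y_j'\|\le\delta_3 .
\end{equation}
The term $w_j$ cancels in the first component of $\mathcal LY_j-\mathfrak D_j$, and the other terms are bounded in $C^1$. So the $Y_j'$ lie in a compact subset of $\mathcal X$.

\subsection{The fixed point argument}

We now prove Proposition \ref{PropMain}. The unknowns are
\[
s\in\cE_\sigma,\quad|\tau|\le1,\quad|\alpha|\le\tfrac14,\quad\xi\in\Xi\ \text{(for each row)},\quad\|Y_j\|\le\delta_3,\quad\|h\|_{L^4(D_0)}\le\delta_1 .
\]
They range over a closed bounded convex set, and they determine $\Phi$. By Lemma \ref{LemRow} and \eqref{corept} we may assume that $\Phi-\Phi^{\rm sh}$ is as small in $C^1(\mathcal U)$ as we wish, and in particular less than $\delta_2$. Then \eqref{runge} and Lemma \ref{LemSheet}(i) give
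\begin{equation}\label{gest}
g:=\Phi-P_*-s\quad\text{satisfies}\quad|g|\le3\delta_2\le\delta_1\ \text{ in }\cN_{t'} .
\end{equation}
Let $(\zeta,V,s')$ be the image of $(g,h,\beta)$ under the map of Theorem \ref{ThInv}, and put
\[
\psi=\Phi+v_*+u\quad\text{in }D_\zeta .
\]
In $\cN\cap D_\zeta$ we have $\psi=\psi_*+s+g+u$. Let $T\ge1$ be a bound for $|\psi|$ over all values of the unknowns and all $\beta\in\mathfrak B$. Put $\delta=\min(\delta_2,1/T)$ and let $\omega_s$ satisfy \eqref{close}. The quantities $\cS$ and $F=F(\Sigma_\zeta,\beta,\omega_s)$ are computed with $\omega_s$. On the line $y=2H$ and on the circles $C_j$ the function $\psi$ is bounded independently of $L$. So for large $L$ we have $|\psi|<L$ there, and hence $|\Omega(\psi)|\le\|\omega_0\|_{L^1}+1$.

We have already defined $s'$ and $Y_j'$. Let $\tau'$ be the point of $[-1,1]$ nearest to $\tau+\int_0^{2\pi}\psi_y^2(x,0)\,dx-F$, and put
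\begin{align*}
\alpha'&=\alpha+\frac{\cS(\{y=2H\})+F}{4\pi^3iB_1B_2},\\
\hat\xi'_k&=\hat\xi_k+\hat E_k/A_k\ \ (k\ne n/2),\qquad\hat\xi'_{n/2}=0,\qquad\text{where }E_j=\frac{i\,\cS(C_j)}{4\pi\gamma_j},\\
h'&=\big[\ell^2(\omega_s-\omega_s^L)(\psi)-\ell_0^2\chi\,\omega_0(\psi_*+s+u)\big]\circ\Theta .
\end{align*}

\medskip\noindent{\it The new values lie in the same set.} For $s'$, $\tau'$ and $Y_j'$ this is already known, and $|\alpha'|\le1/4$ by Lemma \ref{LemSheet}(iii).

The residue theorem gives $\int_{C_j}(W^{\rm pt})^2dz=-4\pi i\gamma_jE_j^{\rm pt}$. By \eqref{corept} we can arrange that $|W-W^{\rm pt}|$ is bounded on $C_j$ by a constant independent of $n$. Then the bound for $W^{\rm pt}$ in Lemma \ref{LemRow} yields $E_j=E_j^{\rm pt}+O(\log n)$, so \eqref{Eest} holds with $E$ in place of $E^{\rm pt}$. We have $A_k\ge n^2/32$ for $|k|\le n/4$ and $A_k\ge1/2$ for $k\ne n/2$. Thus $\hat\xi'_k=O(n^{-2}\log n)$ in the first range and $\hat\xi'_k=O(n^3\log n)$ for all $k$. Hence $\xi'\in\Xi$ if $n$ was taken large.

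In the estimate of $h'$, the constant $C$ depends only on the admissible triple. By \eqref{close}, $|h'|\le C$ everywhere. By \eqref{gest}, $|h'|\le C\delta_2$ in $D_0\cap\cN_{t'}$. The same bound holds at the points of $D_0\setminus\cN$ where $|\Phi-s|\ge C_0$, because $\omega_0(\psi)=0$ there. By \eqref{runge} and Lemma \ref{LemSheet}(i), the rest of $D_0$ is covered by $\cN\setminus\cN_{t'}$, by $D_0\setminus(\cN\cup\mathcal Z)$, by the two strips removed from $\mathcal U$, and by the exceptional set of that lemma. Its area is at most $C\delta_2$. Therefore
\begin{equation}\label{hest}
\|h'\|_{L^4}\le C\delta_2^{1/4}\le\delta_1 ,
\end{equation}
and this is the condition by which $\delta_2$ is chosen.

The map from the old values to the new ones is continuous. For fixed $L$ the functions $\psi\circ\Theta$ are bounded in $C^1$. So the functions $h'$ are equicontinuous on $D_0\cap\cN$ and on $D_0\setminus\cN$, and they form a precompact set in $L^4$. By Schauder's theorem there is a fixed point.

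\medskip\noindent{\it A fixed point is a wave.} Since $s'=s$, the function $\psi$ satisfies all the boundary conditions in \eqref{P}, and $\Pi\zeta=0$. Since $\mathfrak D_j=0$, we have $\psi=\sgn\gamma_j\,(\hat L_j+U_j)$ in the $j$th core. By the choice of $R$, this gives $|\psi|<L-2C_0$ on the boundaries of the cores. The function $\Phi$ is harmonic outside the cores, and $|\psi-\Phi|<C_0$. So the maximum principle shows that $|\psi|<L$ outside the cores, and there $\omega_s^L(\psi)=0$. Hence
\[
2\pi\nu=\ell^2\omega_s^L(\psi)+\varpi\quad\text{in }D_\zeta ,
\]
where $\varpi=\sgn\gamma_j\,\varrho_j^{-2}(b_j\cdot X)\mathbf 1_{\DD_1}$ in the $j$th core and $\varpi=0$ elsewhere. Adding the equations for $\Phi$, $v_*$ and $u$, and using $h'=h$, we find
\[
-\Delta\psi=\ell^2\omega_s(\psi)+\varpi .
\]
It remains to show that all $b_j$ vanish.

Lemma \ref{LemSheet}(ii) excludes $\tau=\pm1$. So the equalities $\tau'=\tau$, $\alpha'=\alpha$ and \eqref{force} give
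\[
\cS(\{y=0\})=\cS(\{y=2H\})=\cS(\Sigma_\zeta)=-F .
\]
One row lies below the line $y=2H$ and the other above it. By \eqref{stokes}, it follows that $\sum_j\cS(C_j)=0$, that is $\sum_j\gamma_jE_j=0$, for each row. On the other hand, $\xi'=\xi$ means that $E_j=(-1)^jc$ with one constant $c$ for the row. Thus $c\sum_j|\gamma_j|=0$, and $\cS(C_j)=0$ for every $j$.

Using \eqref{stokes} inside $C_j$, we now get $\int_{\DD_1}(b_j\cdot X)\nabla U_j\,dX=0$. We take the scalar product with $b_j$ and integrate by parts:
\[
|b_j|^2\int_{\DD_1}U_j\,dX=\int_{\partial\DD_1}(b_j\cdot X)^2U_j .
\]
The left-hand side is at least $|b_j|^2(\int_{\DD_1}U-\pi\delta_3)$, and the right-hand side is at most $\pi\delta_3|b_j|^2$. For small $\delta_3$ this forces $b_j=0$.

So $\psi$ solves \eqref{P}. By Lemma \ref{LemReg} the surface is smooth and $\|\zeta\|_{C^m}<\epsilon$. Elliptic regularity gives $\psi\in C^\infty(\bar D_\zeta)$. Proposition \ref{PropMain} is proved. \qed

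\medskip\noindent{\it Even waves.} Suppose that $\Sigma_0$ is symmetric about $x=0$ and that the $\varphi_i$ are even. Then the proposition holds with an even solution. To see this, take $\vartheta$ and the extension operator compatible with the reflection, and apply Sect.~3 in spaces of even functions. Replace $P$ by its even part, and $\mathcal Z$ by its intersection with its mirror image; this at most doubles the exceptional area. Omit the phase $\pi/2n$ in \eqref{row}. Then $\gamma_{-j}=\gamma_j$ identically in $s$, and the cosines at nodes which are not mirror images differ by at least $8/n^2$. So we again obtain a list.

Restrict the unknowns by requiring that $h$ be even, $\alpha\in i\RR$, $\xi_{-j}=-\bar\xi_j$, and that $Y_{-j}$ be the mirror image of $Y_j$. Then $\psi$ is even, $\cS(\{y=2H\})$ is real, and $E_{-j}=-\bar E_j$. Hence the map preserves these restrictions, and Schauder's theorem applies to the smaller convex set.

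\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{Th2}]
Replace $f$ by a partial sum of its Fourier series, of order at least $N$, which is close to $f$ in $C^m$. Let $\Sigma_0$ be its scaled graph and $\beta_0=(\Lambda/2\pi,r)$. Choose $\omega_0\in C_0^\infty(\RR)$ which is a polynomial on a neighbourhood of $I\cup[0,1]$, is close to $\omega_*$ there, and has $\omega_0'(1)\ne0$. The resulting triple is admissible.

Since $\vartheta$ is vertical, $\Sigma_\zeta$ is obtained by adding $\zeta\vartheta_y$ to the graph. Let $\Pi\zeta$ consist of the real Fourier coefficients of $\zeta\vartheta_y$ of order at most $N$; in the even case take only the cosine coefficients. Apply Proposition \ref{PropMain} with $L$ so large that $I\subset[-L,L]$. We may increase $T$ and decrease $\delta$ in its conclusion, so assume $T\ge L$ and $\delta<\epsilon/2$. Let $\omega_s$ be the Bernstein polynomial of $\omega_0+\omega_s^L$ on $[-T,T]$, of a large degree independent of $s$. This family is continuous in $s$ and satisfies \eqref{close}. The proposition gives the required wave.
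\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
The conditions \eqref{nec} are closed, so their necessity follows from Proposition \ref{PropNec}.

For sufficiency, consider all quadruples $(\Sigma_0,\mathfrak R,c,m)$ of the following kind. The profile $\Sigma_0$ has a parametrization $Z_0$ such that $Z_0-\mathrm{id}$ is a trigonometric polynomial with coefficients in $\mathbb Q+i\mathbb Q$. The set $\mathfrak R\subset\{\ell>0\}$ is a closed rectangle with rational vertices, $c\in\mathbb Q$, and $m\ge1$ is an integer. Finally,
\begin{equation}\label{quadr}
Q_\beta>0\ \text{ on }\Sigma_0,\qquad\int_{\Sigma_0}(Q_\beta+2\ell^2c)\,dx>0\qquad\text{for all }\beta\in\mathfrak R .
\end{equation}
There are countably many quadruples. For each of them let $\mathcal O'$ be the interior of the set of all $\omega\in C^\infty(\RR)$ such that, for every $\beta\in\mathfrak R$, problem \eqref{P} has a solution whose surface has a parametrization within $1/m$ of $Z_0$ in $C^m$. If $Z_0(-\cdot)=-\overline{Z_0}$, we require the solution to be even. Put
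\[
\mathcal O=\mathcal O'\cup\Big\{\omega:\int_0^1\omega<c\Big\}.
\]
This set is open. We claim that the polynomials in $\mathcal O$ are dense in the space of entire functions that are real on $\RR$. They are then dense in $C^\infty(\RR)$ as well.

It is enough to approximate, on a disc $\{|p|\le p_0\}\subset\CC$ with $p_0>2$, a real polynomial $\omega_1$ with $\omega_1'(1)\ne0$ and $\int_0^1\omega_1\ge c$. Take $\omega_0\in C_0^\infty(\RR)$ equal to $\omega_1$ on $[-p_0,p_0]$. By \eqref{quadr}, the triple $(\Sigma_0,\beta_0,\omega_0)$ is admissible for every $\beta_0\in\mathfrak R$. Apply Proposition \ref{PropMain} to it with $N'=0$ and a small $\epsilon$. There is now no parameter $s$, and a list is just a finite set of numbers. Finitely many of the neighbourhoods $\mathfrak B$ cover $\mathfrak R$. Take the union of their lists and one large $L>p_0$. We obtain $\delta$ and $T>p_0$ such that
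\[
\big\{\omega\in C^\infty(\RR):\ |\omega-\omega_0-\omega^L|<\delta\text{ on }[-T,T]\big\}\subset\mathcal O' .
\]
The function equal to $\omega_1$ on the disc and to $\omega_0+\omega^L$ on $[-T,T]$ is continuous on the union of these sets and holomorphic in its interior, and the union has connected complement. By Mergelyan's theorem this function is a uniform limit of polynomials, which may be taken real. The claim follows.

Let $\mathcal G$ be the intersection of all the sets $\mathcal O$. By Baire's theorem it is a dense $G_\delta$ subset of $C^\infty(\RR)$. The same theorem, applied in the space of real entire functions, shows that it contains such functions.

Finally, let $\omega\in\mathcal G$ and let $\Sigma$ satisfy \eqref{nec} for some $\Lambda$ and $r$. Lowering $\Sigma$ slightly makes both inequalities strict. After scaling, we can therefore approximate $\Sigma$ arbitrarily well by a profile $\Sigma_0$ of the above kind, symmetric if $\Sigma$ is, for which they remain strict. Choose a rectangle $\mathfrak R\ni(\Lambda/2\pi,r)$ and a rational $c<\int_0^1\omega$ so that \eqref{quadr} holds. For every $m$ the function $\omega$ lies in the corresponding set $\mathcal O$, and hence in $\mathcal O'$. Thus $\Sigma_0$ is a limit of free surfaces of waves with the given $\omega$, $\Lambda$ and $r$, and so is $\Sigma$.
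\end{proof}

\end{document}
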